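\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theoremAlph}{Theorem}
\renewcommand{\thetheoremAlph}{\Alph{theoremAlph}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{conjecture*}{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
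\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{Log canonical thresholds and zeros of $p$-adic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K/\Q_p$ be a finite extension and $\fa$ an ideal of convergent power series over $K$ in $n$ variables. We prove that its $K$-analytic and geometric log canonical thresholds satisfy $\lct_K(\fa)\le\sqrt{n\lct(\fa)}$ as soon as $p$ exceeds a bound depending only on $n$. The inequality is sharp, and its restriction to homogeneous polynomials contains the Ax--Kochen theorem on Artin's conjecture. We also show that in the Ax--Kochen theorem the number of equations can be replaced by the codimension. If any number of forms of degrees $d_1\ge d_2\ge\cdots$ in $n$ variables define a locus of codimension $c$, and $n>d_1^2+\cdots+d_c^2$, then they have a nontrivial common zero in $K$ whenever $p$ is large in terms of $c$ and $d_1$. Both results rest on a weighted Chevalley--Warning theorem in characteristic zero, applied to spaces of jets.
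\end{abstract}

\maketitle

\section{Introduction}

The theorem of Ax and Kochen concerns a fixed number of $p$-adic forms of fixed degrees. We show that it is a special case of an inequality between two invariants of an arbitrary analytic singularity, an inequality which mentions neither degrees nor the number of equations. The same method produces zeros of systems of forms which may have far more equations than variables.

\subsection{On log canonical thresholds}

Let $K/\Q_p$ be a finite extension, and let $\fa=(f_1,\ldots,f_r)$ be a nonzero ideal of convergent power series in $x_1,\ldots,x_n$ over $K$ which vanishes at the origin. Put $|\fa(x)|=\max_j|f_j(x)|$ and
\[\lct_K(\fa)=\sup\{s\ge0: |\fa|^{-s}\text{ is integrable on a neighborhood of }0\text{ in }K^n\}.\]
The number $-\lct_K(\fa)$ is the largest real pole of Igusa's local zeta function, and it governs the number of solutions of the congruences defined by $\fa$ \cite{Igusa,VZ}. Its geometric counterpart is the log canonical threshold $\lct(\fa)$, which is at most the codimension of the zero locus of $\fa$ over $\overline K$.

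Both thresholds are computed on a log resolution, but only divisors with $K$-points contribute to $\lct_K(\fa)$. Consequently $\lct(\fa)\le\lct_K(\fa)$. An upper bound for $\lct_K(\fa)$ asserts that certain rational points exist, and so it must depend on the arithmetic of $K$. If $\nu$ is the order of vanishing of $\fa$ at the origin, the elementary estimate is
\begin{equation}\label{eq:trivial}
\lct_K(\fa)\le n/\nu\le n\lct(\fa).
\end{equation}
For a single polynomial in $n\ge2$ variables, Segers \cite{Segers} proved that every pole of the zeta function has real part at least $-n/2$. Over the real numbers linear growth in $n$ is unavoidable, as $x_1^2+\cdots+x_n^2$ shows. Our main result is that for large $p$ the growth is only a square root.

\begin{theoremAlph}\label{thm:A}
For every $n\ge1$ there exists $p_0(n)$ with the following property. Let $p>p_0(n)$, let $K/\Q_p$ be a finite extension, and let $\fa$ be a nonzero ideal of convergent power series in $n$ variables over $K$, of order $\nu\ge1$ at the origin. Then
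\[\lct_K(\fa)\le\sqrt{n\lct(\fa)}.\]
Equality holds if and only if $\lct_K(\fa)=n/\nu$ and $\lct(\fa)=n/\nu^2$.
\end{theoremAlph}

The exceptional primes depend only on $n$, although the ideals range over an infinite-dimensional space. Equality is attained for every value of $\nu$, and some restriction on $p$ is necessary (see Example \ref{ex:sharp}). In terms of congruences, Theorem \ref{thm:A} is a version of Warning's second theorem with no hypothesis on the degree.

\begin{corollary}\label{cor:congruences}
Let $p>p_0(n)$ and suppose $f\in\Z_p[x_1,\ldots,x_n]$ has a zero in $\Z_p^n$. There is a constant $C_f>0$ such that for all $m\ge1$ the congruence $f\equiv0\pmod{p^m}$ has at least $C_f\,p^{m(n-\sqrt n)}$ solutions.
\end{corollary}

\subsection{On Artin's conjecture}

For systems of forms, the conjecture reads as follows.

\begin{conjecture*}[Artin]
Let $K/\Q_p$ be a finite extension. Forms $F_1,\ldots,F_r\in K[x_1,\ldots,x_n]$ of positive degrees $d_1,\ldots,d_r$ have a nontrivial common zero in $K$ whenever $n>d_1^2+\cdots+d_r^2$.
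\end{conjecture*}

The conjecture fails over $\Q_2$ by an example of Terjanian \cite{Terjanian}, and in fact over every $K$ \cite{ArkhipovKaratsuba,Alemu}. Ax and Kochen \cite{AxKochen} proved that it holds when $p$ is large in terms of the degrees. Brown \cite{Brown} gave an explicit but enormous bound for the exceptional primes, and Denef \cite{Denef} found a geometric proof. Good bounds are available in a few small degrees. In particular, Beneish and Keyes \cite{BK}, improving on Wooley \cite{Wooley}, proved the conjecture for one form of degree $7$ (resp.\ $11$) when the residue field has more than $679$ (resp.\ $7393$) elements. Kartas \cite{Kartas} recently obtained a perfectoid analogue.

Suppose that forms of degree $d$ have no nontrivial common zero in $K$, and let $\fa$ be the ideal they generate. By compactness $|\fa(x)|$ is comparable to $|x|^d$, so that $\lct_K(\fa)=n/d$. For $p>p_0(n)$, Theorem \ref{thm:A} then says
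\begin{equation}\label{eq:anisotropic}
n\le d^2\lct(\fa).
\end{equation}
Since $r$ forms generate an ideal of threshold at most $r$, this recovers the Ax--Kochen theorem in equal degrees. It also constrains the extremal case: a form of degree $d$ in exactly $d^2$ variables with no nontrivial zero must have log canonical threshold $1$.

Inequality \eqref{eq:anisotropic} suggests that the codimension, rather than the number of equations, is the quantity that matters in Artin's conjecture. Our second theorem confirms this for arbitrary degrees.

\begin{theoremAlph}\label{thm:B}
For all $c,d\ge1$ there exists $p_1(c,d)$ with the following property. Let $p>p_1(c,d)$ and let $K/\Q_p$ be a finite extension. Suppose $F_1,\ldots,F_r\in K[x_1,\ldots,x_n]$ are forms of degrees $d\ge d_1\ge\cdots\ge d_r\ge1$ whose zero locus in $\A^n_{\overline K}$ has an irreducible component of codimension $c$. If
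\[n>d_1^2+\cdots+d_c^2,\]
then $F_1,\ldots,F_r$ have a nontrivial common zero in $K$. More precisely, the Zariski closure of their common zeros in $K^n$ has codimension at most $d_1^2+\cdots+d_c^2$.
\end{theoremAlph}

We always have $c\le r$, so Theorem \ref{thm:B} contains the Ax--Kochen theorem for systems. Neither the bound on $n$ nor the bound on $p$ depends on $r$, and the component of codimension $c$ need not be defined over $K$. Applying Ax--Kochen to $c$ general elements of the ideal does not give the theorem, because the resulting zero may lie on a residual component. As an illustration, take the $n$ partial derivatives of a form of degree $d+1$ whose singular locus in $\A^n_{\overline K}$ has codimension $c$. There are as many equations as variables, yet for $n>cd^2$ and $p>p_1(c,d)$ the form has a nontrivial singular zero in $K$.

Our theorems enlarge the scope of the Ax--Kochen theorem, but they do not shrink its set of exceptional primes. We obtain no explicit values for $p_0$ or $p_1$, and no improvement of the numerical bounds in \cite{BK}. In particular, we do not settle whether Artin's conjecture in degree $d$ holds for all $p$ exceeding a polynomial in $d$.

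The proofs draw on several earlier ideas. As in the work of Lang \cite{Lang} and Greenberg \cite{Greenberg}, we treat the coefficients of a truncated power series as new variables. Koll\'ar \cite{Kollar} used singularities of pairs to produce geometrically irreducible subvarieties, in his proof that pseudo-algebraically closed fields of characteristic zero are $C_1$; see also \cite{HogadiXu}. We take a minimal log canonical center for this purpose. Our bound on its codimension is a weighted variant of an estimate of de Fernex, Ein and Musta\c t\u a \cite{dFEM03}, proved by the vanishing method of Esnault and Viehweg \cite{EV}. Hypotheses involving only the $c$ largest degrees are familiar from the vanishing theorem of Bertram, Ein and Lazarsfeld \cite{BEL}.

Two further observations remove the number of equations and the degree. Letting $m$ points collide shows that the equations for $m$-term jets have threshold at most $m\lct(\fa)$. Giving the coefficient of $t^l$ the weight $l$ makes the $l$th equation have weighted degree at most $l$, whatever the degree of the original polynomial. Finally, the ascending chain condition for thresholds \cite{dFEM10} reduces Theorem \ref{thm:A} to polynomials of bounded degree with no loss in the constant.

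\subsection{Notation and organization}

The following conventions are used throughout:
\begin{itemize}
\item $k$ is a field of characteristic zero, with algebraic closure $\overline k$;
\item $v$ is the valuation of a valued field, and the valuation of a tuple is the least valuation of its entries;
\item $\fm=(x_1,\ldots,x_n)$, and the \emph{order} of $\fa$ is the largest $\nu$ with $\fa\subset\fm^\nu$;
\item all thresholds are taken at the origin.
\end{itemize}
We call $k$ \emph{PAC} if every geometrically irreducible $k$-variety has a $k$-point. Its $k$-points are then Zariski dense, and every regular extension of $k$ embeds over $k$ in an elementary extension of $k$ \cite[Chapter 11]{FriedJarden}.

Section \ref{sec:CW} proves the weighted Chevalley--Warning theorem. Section \ref{sec:jets} bounds the thresholds of jet equations. In Section \ref{sec:bounded} we combine the two over $k((t))$ and transfer the result to $p$-adic polynomials of bounded degree. Theorems \ref{thm:A} and \ref{thm:B} are proved in Section \ref{sec:proofs}.

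\section{A weighted Chevalley--Warning theorem}\label{sec:CW}

For a prime divisor $E$ over $\A^N_{\overline k}$, let $A(E)$ be its log discrepancy. If $\fb\subset k[y_1,\ldots,y_N]$ is a nonzero ideal vanishing at the origin, then
\[\lct(\fb)=\inf_E\frac{A(E)}{\ord_E\fb},\]
where $E$ runs over the divisors whose center contains the origin. We put $\lct(0)=0$. The threshold is unchanged by extending $k$ or by adding unused variables. Given positive integers $w=(w_1,\ldots,w_N)$, write $\deg_wG$ for the degree of a polynomial $G$ when $y_j$ has weight $w_j$, with $\deg_w0=0$.

\begin{theorem}\label{thm:CW}
Let $G_1,\ldots,G_s\in k[y_1,\ldots,y_N]$ vanish at the origin. There exist rational numbers $c_1,\ldots,c_s\in[0,1]$ and a geometrically irreducible closed $k$-subvariety $Z\subset\A^N$, on which every $G_\alpha$ vanishes, with the following properties.
\begin{enumerate}[label=(\roman*)]
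\item For every $\beta\le s$ we have $c_1+\cdots+c_\beta\le\lct(G_1,\ldots,G_\beta)$.
\item Suppose $J\subset\{1,\ldots,N\}$ is such that the $y_j$ with $j\notin J$ form a transcendence basis of $k(Z)/k$. Then for all positive integer weights $w$,
\[\sum_{j\in J}w_j\le\sum_{\alpha=1}^sc_\alpha\deg_wG_\alpha.\]
\item The number $c_\alpha$ depends only on $G_1,\ldots,G_\alpha$, and is unchanged by adding unused variables.
\end{enumerate}
\end{theorem}

Note that $\#J=\codim Z$. With all weights equal to $1$, part (ii) gives $\codim Z\le\sum c_\alpha\deg G_\alpha$, which is the shape of Warning's second theorem.

\begin{example}
Let $G_1$ be the norm form of an extension of $k$ of degree $N$. Its zero locus is a union of $N$ conjugate hyperplanes, and the only possible $Z$ is the origin. Here $c_1=1$, and (ii) is an equality for unit weights.
\end{example}

\subsection{Facts about thresholds}

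We use the following standard properties. Parts (i)--(iv) can be found in \cite{Mustata}, and part (v) is the main theorem of \cite{dFEM10}.

\begin{lemma}\label{lem:facts}
Let $\fa,\fb$ be polynomial ideals vanishing at the origin.
\begin{enumerate}[label=(\roman*)]
\item If $\fa\subset\fb$ then $\lct(\fa)\le\lct(\fb)$. If $\fa\ne0$ has order $\nu$, and its zero locus has a component of codimension $c$ through the origin, then $1/\nu\le\lct(\fa)\le c$.
\item We have $\lct(\fa+\fb)\le\lct(\fa)+\lct(\fb)$. In $n$ variables, $\lct(\fm^\mu)=n/\mu$.
\item Restriction to a linear subspace does not increase the threshold.
\item Let $R$ be a finitely generated $\Q$-algebra and let $\mathfrak c\subset R[y_1,\ldots,y_N]$ be generated by polynomials without constant term. The function $\xi\mapsto\lct(\mathfrak c_\xi)$ on $\Spec R$ takes finitely many values, and each set $\{\xi:\lct(\mathfrak c_\xi)\le\lambda\}$ is closed.
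\item The thresholds of ideals in a fixed number of variables contain no infinite strictly increasing sequence.
\end{enumerate}
\end{lemma}

For an ideal $\fa\subset\fm$ of power series, each $\fa+\fm^\mu$ is generated by polynomials of degree at most $\mu$, and $\lct(\fa)$ is the decreasing limit of the numbers $\lct(\fa+\fm^\mu)$ \cite{dFM}. It follows from (i) and (ii) that if $\fa$ has order $\nu$, then
\begin{equation}\label{eq:truncation}
1/\nu\le\lct(\fa)\le\lct(\fa+\fm^\mu)\le\lct(\fa)+n/\mu.
\end{equation}

Let $\Delta$ be an effective $\Q$-divisor on a smooth variety $X$ over $\overline k$. The pair $(X,\Delta)$ is \emph{log canonical} if $\ord_E\Delta\le A(E)$ for all divisors $E$ over $X$, and \emph{klt} if the inequality is always strict. A \emph{log canonical center} of a log canonical pair is the center of a divisor for which equality holds. By a theorem of Kawamata \cite[Proposition 1.5]{Kawamata}, every irreducible component of an intersection of two such centers is again one. Hence if a point lies on some log canonical center, there is a smallest center containing it.

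\subsection{Proof of Theorem \ref{thm:CW}}

We first treat a center which is a point.

\begin{lemma}\label{lem:point}
Let $\Omega$ be algebraically closed of characteristic zero, let $e\ge1$, and let $\Delta=\sum c_\alpha\Div G_\alpha$ on $\A^e_\Omega$, where the $G_\alpha$ are nonzero polynomials and $c_\alpha\in\Q_{\ge0}$. Suppose $(\A^e,\Delta)$ is log canonical near a point $z$ and $\{z\}$ is a log canonical center. Then for all positive integer weights,
\[w_1+\cdots+w_e\le W:=\sum_\alpha c_\alpha\deg_wG_\alpha.\]
\end{lemma}

\begin{proof}
Translations preserve weighted degrees, so we may assume $z=(1,\ldots,1)$. Let $\Delta'$ be the pullback of $\Delta$ under $y_j=\eta_j^{w_j}$. It has ordinary degree at most $W$. The map is \'etale over $z$, with fiber
\[\Sigma=\{\eta:\eta_j^{w_j}=1\text{ for all }j\}.\]
Thus $(\A^e,\Delta')$ is log canonical near $\Sigma$, and each $\sigma\in\Sigma$ is the center of a divisor $E_\sigma$ with $\ord_{E_\sigma}\Delta'=A(E_\sigma)$.

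Put $b=\max_\sigma A(E_\sigma)$, and let $H$ be the divisor of a general linear combination of the polynomials $\eta_j^{w_j}-1$. For a small rational $\epsilon>0$ consider
\[D=(1-\epsilon)\Delta'+b\epsilon H.\]
We have $\ord_{E_\sigma}D\ge A(E_\sigma)$, so $(\A^e,D)$ fails to be klt at every point of $\Sigma$. On the other hand $(\A^e,(1-\epsilon)\Delta')$ is klt near $\Sigma$, and $H$ is a general member of a linear system with no base points in $\A^e\setminus\Sigma$. By Bertini's theorem on a log resolution, $(\A^e,D)$ is klt on a punctured neighborhood of $\Sigma$ once $b\epsilon<1$.

Let $\mathcal J$ be the multiplier ideal of the closure of $D$ in $\P^e$. We have shown that the points of $\Sigma$ are isolated points of the subscheme defined by $\mathcal J$. Put $a=\lfloor W\rfloor-e$. For small $\epsilon$ we have $\deg D<a+e+1$, so Nadel's vanishing theorem \cite[Theorem 9.4.8]{Lazarsfeld} gives $H^1(\P^e,\mathcal J(a))=0$. Hence every function on $\Sigma$ is the restriction of a polynomial of degree at most $a$.

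Monomials restrict to characters of the group $\Sigma$, and the character $\prod_j\eta_j^{w_j-1}$ differs from that of every monomial of smaller degree. Linear independence of characters gives $a\ge\sum_j(w_j-1)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CW}]
If $G_\alpha=0$, put $c_\alpha=0$ and omit it from what follows. If no polynomials remain, take $Z=\A^N$. Otherwise put $\Delta_0=0$, and define $c_\alpha$ recursively as the largest number for which
\[\Delta_\alpha=\Delta_{\alpha-1}+c_\alpha\Div G_\alpha\]
gives a log canonical pair near the origin. A log resolution shows that $c_\alpha$ is rational. It lies in $[0,1]$ because $\Div G_\alpha$ passes through the origin. Property (iii) is clear. Write $\Delta$ for the last divisor obtained.

For every $E$ whose center contains the origin,
\[A(E)\ge\ord_E\Delta_\beta\ge(c_1+\cdots+c_\beta)\ord_E(G_1,\ldots,G_\beta),\]
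which proves (i).

By the maximality of $c_\alpha$ there is a divisor $E_\alpha$, whose center contains the origin, such that $\ord_{E_\alpha}\Delta_\alpha=A(E_\alpha)$ and $\ord_{E_\alpha}G_\alpha>0$. Since $\Delta\ge\Delta_\alpha$ and $(\A^N,\Delta)$ is log canonical near the origin, we also have $\ord_{E_\alpha}\Delta=A(E_\alpha)$. So each $G_\alpha$ vanishes on a log canonical center of $\Delta$ through the origin. Let $Z$ be the closure in $\A^N_{\overline k}$ of the smallest such center. Every $G_\alpha$ vanishes on $Z$. By its uniqueness $Z$ is Galois invariant, so it descends to a geometrically irreducible variety over $k$.

For (ii) we may assume $J\ne\emptyset$. Let $\Omega$ be an algebraic closure of $\overline k(y_j:j\notin J)$. The geometric generic fiber of the projection onto the coordinates outside $J$ is $\A^J_\Omega$, and $Z$ meets it in a nonempty finite set. Let $z$ be a point of this set. A log resolution restricts to one of the geometric generic fiber, with the same coefficients along the divisors dominating the base. Hence the restriction of $\Delta$ is log canonical near $z$ and has $\{z\}$ as a log canonical center. Restriction does not increase weighted degrees, so Lemma \ref{lem:point} gives (ii).
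\end{proof}

\section{Thresholds of jet equations}\label{sec:jets}

Let $f_1,\ldots,f_r\in k[[t]][x_1,\ldots,x_n]$ satisfy $f_j(0)=0$, and let $\fa$ be the ideal they generate over the field $k((t))$. Introduce variables $y_{il}$ and polynomials $G_{jl}$ over $k$ by
\begin{equation}\label{eq:jets}
x_i=\sum_{l\ge0}y_{il}t^l,\qquad f_j(x)=\sum_{l\ge0}G_{jl}(y)\,t^l.
\end{equation}
The polynomial $G_{jl}$ vanishes at $y=0$ and involves only the $y_{il'}$ with $l'\le l$.

\begin{lemma}\label{lem:collision}
For every $m\ge1$, the ideal $\fb_m=(G_{jl}:1\le j\le r,\ 0\le l<m)$ satisfies $\lct(\fb_m)\le m\lct(\fa)$.
\end{lemma}

\begin{proof}
Let $S=k[[\tau]]$ and
\[B=k[[\tau,t]]\big/\big((t-\tau)(t-2\tau)\cdots(t-m\tau)\big).\]
By Weierstrass division, $B$ is free over $S$ with basis $1,t,\ldots,t^{m-1}$. Substitute $x_i=\sum_{l<m}y_{il}t^l$, and write $f_j(x)=\sum_{l<m}H_{jl}t^l$ in $B[y]$. The polynomials $H_{jl}\in S[y]$ have no constant term, and reduce to $G_{jl}$ modulo $\tau$.

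After inverting $\tau$, the $m$ substitutions $t\mapsto a\tau$ identify $B$ with $k((\tau))^m$. Make the invertible linear change of variables $z_{ia}=\sum_{l<m}y_{il}(a\tau)^l$. The ideal generated by the $H_{jl}$ over $k((\tau))$ becomes $\fa_1+\cdots+\fa_m$, where $\fa_a$ is the copy of $\fa$ in the variables $z_{1a},\ldots,z_{na}$ obtained from the field isomorphism $k((t))\to k((\tau))$, $t\mapsto a\tau$. Each $\fa_a$ has threshold $\lct(\fa)$, so their sum has threshold at most $m\lct(\fa)$ by Lemma \ref{lem:facts}(ii).

Now apply Lemma \ref{lem:facts}(iv) to the $\Q$-subalgebra $R\subset S$ generated by the coefficients of the $H_{jl}$. The bound holds at the generic point of $\Spec R$, and therefore also at the point $\tau=0$.
\end{proof}

Theorem \ref{thm:CW}(i) and Lemma \ref{lem:collision} will bound the partial sums of a sequence of coefficients. We need to convert this into a bound on weighted sums without losing a factor of $2$.

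\begin{lemma}\label{lem:average}
Let $c_1,c_2,\ldots$ be nonnegative real numbers with $\sum_{l<m}c_l\le\lambda m$ for all $m$. Then
\[\liminf_{m\to\infty}\frac1{m^2}\sum_{l<m}lc_l\le\frac\lambda2.\]
\end{lemma}

\begin{proof}
Put $V_L=\sum_{l\le L}lc_l$. If the conclusion fails, there is $\beta>\lambda/2$ with $V_L\ge\beta L(L+1)$ for all large $L$. Partial summation then gives
\[\sum_{l\le L}c_l=\frac{V_L}L+\sum_{l<L}\frac{V_l}{l(l+1)}\ge2\beta L-O(1),\]
contrary to the hypothesis.
\end{proof}

\section{Ideals generated in bounded degree}\label{sec:bounded}

Fix $n$. For $\nu\ge1$ and $\lambda\ge\nu^{-2}$, define
\begin{equation}\label{eq:Phi}
\Phi(\lambda,\nu)=\max\Big\{\sum_{i=1}^n\kappa_i:\ \kappa_i\ge0,\quad\kappa_1\ge\frac1\nu,\quad\sum_{i=1}^n\kappa_i^2\le\lambda\Big\}.
\end{equation}
This is increasing in $\lambda$. If $\lambda\ge n/\nu^2$ it equals $\sqrt{n\lambda}$. Otherwise the maximum occurs at $\kappa_1=1/\nu$, and
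\begin{equation}\label{eq:strict}
\Phi(\lambda,\nu)=\frac1\nu+\sqrt{(n-1)\Big(\lambda-\frac1{\nu^2}\Big)}<\sqrt{n\lambda}\qquad\text{for }\ \frac1{\nu^2}\le\lambda<\frac n{\nu^2}.
\end{equation}
In particular $\Phi$ is continuous in $\lambda$. In bounded degree we prove the following refinement of Theorem \ref{thm:A}. The strict inequality in \eqref{eq:strict} will later absorb the error made in truncating power series.

\begin{theorem}\label{thm:bounded}
For all $n,\mu\ge1$ there exists $p_2(n,\mu)$ with the following property. Let $p>p_2(n,\mu)$, let $K/\Q_p$ be finite, and let $\fa\subset K[x_1,\ldots,x_n]$ be a nonzero ideal of order $\nu\ge1$ generated in degree at most $\mu$. Then $\lct_K(\fa)\le\Phi(\lct(\fa),\nu)$.
\end{theorem}

We use the Ax--Kochen--Ershov principle \cite{AxKochen,Ershov} in two forms. Two henselian valued fields of residue characteristic zero are elementarily equivalent if their residue fields and their value groups are. An extension of such fields is elementary if the induced extensions of residue fields and value groups are.

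In particular, let $K_1,K_2,\ldots$ be $p$-adic fields whose residue characteristics tend to infinity, and let $K^*$ be a nonprincipal ultraproduct. Its residue field $k$ has characteristic zero and is PAC \cite{Ax}, and
\begin{equation}\label{eq:AKE}
K^*\equiv k((t))\quad\text{as valued fields.}
\end{equation}

\subsection{Certificates}

To apply \eqref{eq:AKE}, we replace integrability by a condition on valuations. For a tuple $u=(u_1,\ldots,u_n)$ of nonzero rational functions of $x_1,\ldots,x_n$, let
\[D_u=\Big(\frac1{u_i}\frac{\partial u_i}{\partial x_j}\Big)_{1\le i,j\le n}.\]
For $\fa=(f_1,\ldots,f_r)$, write $v(\fa(x))=\min_jv(f_j(x))$.

\begin{definition}
Let $\fa\subset K[x_1,\ldots,x_n]$ be an ideal over a valued field $K$, and let $\theta\in\Q_{>0}$. A \textbf{$\theta$-certificate} for $\fa$ consists of a finite set of tuples $u$ as above, a nonzero polynomial $g$ divisible by all their numerators and denominators, and elements $\rho,\gamma$ of the value group, subject to the following condition. For every $x\in K^n$ with $v(x)\ge\rho$ and $g(x)\ne0$, one of the tuples $u$ has $D_u(x)$ invertible and
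\begin{equation}\label{eq:certificate}
-v(\det D_u(x))\ge\theta\,v(\fa(x))-\gamma.
\end{equation}
The \textbf{size} of the certificate is the maximum of $\deg g$ and the number of tuples.
\end{definition}

For fixed $\theta$ and generators of bounded degree, having a $\theta$-certificate of size at most a given bound is a first-order condition on the coefficients. Having a $\theta$-certificate is preserved by linear changes of coordinates, and by multiplying the generators by nonzero constants.

Certificates come from resolutions. Let $\fa$ be a nonzero ideal vanishing at the origin, over a field of characteristic zero, and choose a log resolution $h\colon Y\to\A^n$ over that field. We can cover $Y$ by finitely many open sets $U$ with \'etale coordinates $u_1,\ldots,u_n$ such that
\begin{equation}\label{eq:monomial}
\fa\O_U=\Big(\prod_iu_i^{N_i}\Big),\qquad\det\Big(\frac{\partial x_j}{\partial u_i}\Big)=(\text{unit})\cdot\prod_iu_i^{A_i-1}.
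\end{equation}
Regard the $u_i$ as rational functions of $x$. Choose $g\ne0$ divisible by their numerators and denominators, such that $h$ is an isomorphism over $g\ne0$.

\begin{lemma}\label{lem:certificate}
Suppose the ground field $K$ is a finite extension of $\Q_p$. Then $\theta=\lct_K(\fa)$ is one of the ratios $A_i/N_i$, and for suitable $\rho,\gamma$ the tuples $u$ and the polynomial $g$ form a $\theta$-certificate.
\end{lemma}

\begin{proof}
Let $y\in U(K)$ lie over the origin, and put $I=\{i:u_i(y)=0\}$. On a small neighborhood of $y$ in $Y(K)$, away from $g\circ h=0$, we have $v(u_i)\ge0$ for $i\in I$ and
\[v(\fa)=\sum_{i\in I}N_iv(u_i)+\text{const},\qquad-v(\det D_u)=\sum_{i\in I}A_iv(u_i)+\text{const}.\]
The map $Y(K)\to K^n$ is proper, so finitely many such neighborhoods cover the preimage of a small ball about the origin. The change of variables formula shows that $\theta$ is the least of the ratios $A_i/N_i$, over all such $y$ and all $i\in I$ with $N_i>0$. Thus $A_i\ge\theta N_i$ for $i\in I$, and \eqref{eq:certificate} follows.
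\end{proof}

\subsection{The inequality over $k((t))$}

\begin{proposition}\label{prop:laurent}
Let $k$ be PAC of characteristic zero, and let $\fa\subset k((t))[x_1,\ldots,x_n]$ be a nonzero ideal of order $\nu\ge1$ with $\lct(\fa)\le\lambda$. If $\fa$ has a $\theta$-certificate, then $\theta\le\Phi(\lambda,\nu)$.
\end{proposition}

\begin{proof}
We find a geometrically irreducible family of approximate zeros, bound its codimension from above by Theorem \ref{thm:CW}, and bound it from below by the certificate.

\medskip\noindent\textit{Normalization.} Let $f_1,\ldots,f_r$ be the generators, with $f_1$ of order $\nu$. Scale $f_1$ so that its homogeneous part of degree $\nu$ is integral and nonzero modulo $t$. After a linear change of coordinates over $k$, the coefficient of $x_1^\nu$ is a unit. Now substitute $t^ax$ for $x$, with $a$ large, and rescale the generators. We may then assume that
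\begin{itemize}
\item all $f_j$ lie in $k[[t]][x]$;
\item modulo $t$, the polynomial $f_1$ is homogeneous of degree $\nu$ and monic in $x_1$;
\item the certificate has $\rho=0$.
\end{itemize}

\medskip\noindent\textit{The upper bound.} Set $y_{i0}=0$ in \eqref{eq:jets}, so that $G_{j0}=0$, and give $y_{il}$ the weight $l$ for $l\ge1$. Since the coefficients of $f_j$ are integral, $\deg_wG_{jl}\le l$. List the $G_{jl}$ in order of increasing $l$.

For $m\ge2$, apply Theorem \ref{thm:CW} to the $G_{jl}$ with $l<m$, in the $n(m-1)$ variables $y_{il}$ with $1\le l<m$. We obtain a variety $Z_m$ and numbers $c_{jl}$, which by part (iii) do not depend on $m$. Put $c_l=\sum_jc_{jl}$. Part (i), Lemma \ref{lem:collision} and Lemma \ref{lem:facts}(iii) give
\begin{equation}\label{eq:partial}
\sum_{l<m}c_l\le\lambda m.
\end{equation}

We claim that in $k(Z_m)$ the functions $y_{1l}$ with $l<m/\nu$ are algebraic over the subfield $k_0$ generated by the $y_{il}$ with $i\ge2$. Let $\Omega$ be an algebraic closure of $k(Z_m)$, and fix $x_i=\sum_{l<m}y_{il}t^l\in k_0[t]$ for $i\ge2$. By Hensel's lemma, $f_1$ is a monic polynomial of degree $\nu$ in $x_1$ times a polynomial congruent to $1$ modulo $t$. If $x_1\in\Omega[[t]]$ and $v(f_1(x))\ge m$, then $v(x_1-\zeta)\ge m/\nu$ for one of the $\nu$ roots $\zeta$ of the monic factor. So there are at most $\nu$ possibilities for $x_1$ modulo $t^{\lceil m/\nu\rceil}$. Each $y_{1l}$ with $l<m/\nu$ therefore has finitely many images under the automorphisms of $\Omega$ over $k_0$, which proves the claim.

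By the claim, we can choose among the coordinates a transcendence basis of $k(Z_m)/k$ which contains no $y_{1l}$ with $l<m/\nu$. Let $J$ index the remaining coordinates, and put $e_i=\#\{l:(i,l)\in J\}$. Any $e_i$ distinct positive integers have sum at least $e_i^2/2$. Theorem \ref{thm:CW}(ii) therefore gives
\begin{equation}\label{eq:upper}
\codim Z_m=\sum_ie_i,\qquad e_1\ge\frac m\nu-1,\qquad\sum_ie_i^2\le2\sum_{l<m}lc_l.
\end{equation}

\medskip\noindent\textit{The lower bound.} This is a form of the standard relation between the codimension of a family of arcs and log discrepancies; compare \cite{ELM}. Let $L$ be obtained from $k(Z_m)$ by adjoining independent variables $y_{il}$ for $l\ge m$, and let $\xi\in L[[t]]^n$ have coordinates $\xi_i=\sum_{l\ge1}y_{il}t^l$. Then $v(\fa(\xi))\ge m$. Also $g(\xi)\ne0$, since otherwise specializing the new variables would show that $g$ vanishes on a ball in $k(Z_m)((t))^n$.

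As $Z_m$ is geometrically irreducible, $L/k$ is regular. Since $k$ is PAC, $L$ embeds over $k$ in an elementary extension $k'$ of $k$. The extension $k((t))\subset k'((t))$ is elementary, so the certificate remains valid over $k'((t))$ and applies to $\xi$. Thus for one of its tuples $u$, the matrix $D=D_u(\xi)$ over $L((t))$ is invertible and
\begin{equation}\label{eq:det1}
-v(\det D)\ge\theta m-\gamma.
\end{equation}

Any $k$-derivation $\partial$ of $L$ acts on $L((t))$ coefficient by coefficient. It kills $k((t))$ and does not decrease valuations. By the chain rule,
\[D\cdot\partial\xi=\Big(\frac{\partial(u_i(\xi))}{u_i(\xi)}\Big)_{1\le i\le n}\in L[[t]]^n.\]
Hence the lattice $T=L[[t]]^n\cap D^{-1}L[[t]]^n$ contains every vector $\partial\xi$.

Our transcendence basis of $k(Z_m)$, together with the new variables, is a transcendence basis of $L$. Consider the partial derivatives with respect to it. Those in the variables $y_{im}$ show that $T\supset t^mL[[t]]^n$. Those in the basis of $k(Z_m)$ give $\dim Z_m$ elements of $T$ which are linearly independent over $L$ modulo $t^m$. Since $T\subset D^{-1}L[[t]]^n$, we obtain
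\begin{equation}\label{eq:det2}
-v(\det D)\le\dim_L\big(L[[t]]^n/T\big)\le nm-\dim Z_m=n+\sum_ie_i.
\end{equation}

\medskip\noindent\textit{Conclusion.} By \eqref{eq:partial}, \eqref{eq:upper} and Lemma \ref{lem:average}, there is a sequence of $m$ tending to infinity along which each $e_i/m$ converges to some $\kappa_i\ge0$, with $\kappa_1\ge1/\nu$ and $\sum\kappa_i^2\le\lambda$. The constant $\gamma$ does not depend on $m$, so \eqref{eq:det1} and \eqref{eq:det2} give $\theta\le\sum\kappa_i\le\Phi(\lambda,\nu)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:bounded}}

\begin{proof}[Proof of Theorem \ref{thm:bounded}]
Suppose there are counterexamples $(K_i,\fa_i)$ with residue characteristics tending to infinity. We may assume that each $\fa_i$ has $r=\binom{n+\mu}{n}$ generators of degree at most $\mu$, and that the order $\nu$ is constant. Fix a nonprincipal ultrafilter, and say ``almost all'' with respect to it. Let $\fa^*$ be the resulting ideal over the ultraproduct $K^*$, and put $\lambda=\lct(\fa^*)$.

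Choose a log resolution of $\fa^*$, with charts as in \eqref{eq:monomial} and a polynomial $g$. These data spread out over a finitely generated $\Q$-subalgebra $R\subset K^*$. After inverting an element of $R$, they specialize at every point of $\Spec R$ to data of the same kind with the same exponents. By Lemma \ref{lem:facts}(iv), we may also assume that the threshold is constant on $\Spec R$.

As $R$ is finitely presented, its inclusion in $K^*$ is induced by homomorphisms $R\to K_i$, defined for almost all $i$ and taking the generators of $\fa^*$ to those of $\fa_i$. So for almost all $i$ we have $\lct(\fa_i)=\lambda$, and Lemma \ref{lem:certificate} places $\lct_{K_i}(\fa_i)$ in a fixed finite set. Hence this threshold takes a single value $\theta$ for almost all $i$, and $\theta>\Phi(\lambda,\nu)$ by assumption. The same lemma provides $\theta$-certificates of size at most some $s$ independent of $i$.

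Consider the assertion that there exist $r$ polynomials of degree at most $\mu$ which generate an ideal of order $\nu$, with threshold at most $\lambda$, having a $\theta$-certificate of size at most $s$. By Lemma \ref{lem:facts}(iv), this is expressed by a first-order sentence in valued fields of characteristic zero. It holds in almost all $K_i$, hence in $K^*$, and by \eqref{eq:AKE} in $k((t))$ for a PAC field $k$ of characteristic zero. This contradicts Proposition \ref{prop:laurent}.
\end{proof}

\section{Proofs of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Lemma \ref{lem:facts}(v), there is $\delta>0$ such that no polynomial ideal in $n$ variables has its threshold in any of the intervals
\[\Big(\frac n{\nu^2}-\delta,\ \frac n{\nu^2}\Big),\qquad1\le\nu<n.\]
By \eqref{eq:strict}, continuity and compactness, there is an integer $\mu>n$ such that
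\begin{equation}\label{eq:mu}
\Phi\Big(\lambda+\frac n\mu,\ \nu\Big)<\sqrt{n\lambda}\qquad\text{whenever }1\le\nu<n\text{ and }\frac1\nu\le\lambda\le\frac n{\nu^2}-\delta.
\end{equation}
Both $\delta$ and $\mu$ depend only on $n$. Put $p_0(n)=p_2(n,\mu)$. Let $K$ and $\fa$ be as in the theorem, and write $\lambda=\lct(\fa)$.

\medskip\noindent\textit{Case $\lambda\ge n/\nu^2$.} Near the origin $|\fa(x)|\le C|x|^\nu$, so
\[\lct_K(\fa)\le n/\nu\le\sqrt{n\lambda}.\]
The outer terms agree exactly when $\lct_K(\fa)=n/\nu$ and $\lambda=n/\nu^2$.

\medskip\noindent\textit{Case $\lambda<n/\nu^2$.} Since $\lambda\ge1/\nu$, we have $\nu<n$. The number $\lambda$ is a limit of thresholds of polynomial ideals, so the choice of $\delta$ forces $\lambda\le n/\nu^2-\delta$. The ideal $\fa+\fm^\mu$ contains $\fa$, has order $\nu$, and is generated by polynomials of degree at most $\mu$. Theorem \ref{thm:bounded}, \eqref{eq:truncation} and \eqref{eq:mu} give
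\[\lct_K(\fa)\le\lct_K(\fa+\fm^\mu)\le\Phi\Big(\lambda+\frac n\mu,\ \nu\Big)<\sqrt{n\lambda}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:congruences}]
We may assume $f\ne0$ and $f(0)=0$. Since $\lct(f)\le1$, Theorem \ref{thm:A} gives $\theta=\lct_{\Q_p}(f)\le\sqrt n$. In the proof of Lemma \ref{lem:certificate}, take a point $y$ and an index $i\in I$ with $A_i/N_i=\theta$. For a suitable constant $C$, the points near $y$ with $v(u_i)\ge m/N_i+C$ satisfy $v(f)\ge m$. By \eqref{eq:monomial}, their image in $\Z_p^n$ has measure at least a constant times $p^{-\theta m}$. Multiplying by $p^{mn}$ gives the count.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Put $\Sigma=d_1^2+\cdots+d_c^2$.

\medskip\noindent\textit{Laurent series.} We first prove that a nontrivial zero exists when $K=k((t))$, with $k$ PAC of characteristic zero. Scale the forms to have integral coefficients, and suppose they have no nontrivial zero. By Greenberg's theorem \cite{Greenberg}, there is $M_0$ such that they have no primitive common zero modulo $t^{M_0}$.

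Let $M>M_0$. In the notation of \eqref{eq:jets}, apply Theorem \ref{thm:CW} to the $G_{jl}$ with $0\le l<d_jM$, listed in order of increasing $l$, in the variables $y_{il}$ with $0\le l<d_1M$. Each nonzero $G_{jl}$ has degree $d_j$. We obtain a variety $Z$ and numbers $c_{jl}\in[0,1]$.

The ideal $(F_1,\ldots,F_r)$ has threshold at most $c$. By Theorem \ref{thm:CW}(i) and Lemma \ref{lem:collision}, the $c_{jl}$ with $l<d_cM$ therefore sum to at most $cd_cM$. Indices with $l\ge d_cM$ occur only for $j<c$, and there are $(d_j-d_c)M$ of them for each such $j$. Hence
\[\sum_{j,l}c_{jl}\le M(d_1+\cdots+d_c).\]
Theorem \ref{thm:CW}(ii) with unit weights now gives
\begin{equation}\label{eq:codimB}
\codim Z\le\sum_{j,l}c_{jl}d_j\le d_c\sum_{j,l}c_{jl}+\sum_{j<c}(d_j-d_c)\,d_jM\le M\Sigma.
\end{equation}

A $k$-point of $Z$ is a vector $x\in k[t]^n$ with $v(F_j(x))\ge d_jM$ for all $j$. If $v(x)\le M-M_0$, then $t^{-v(x)}x$ is a primitive zero modulo $t^{M_0}$, which is impossible. Since $Z(k)$ is dense in $Z$, the coordinates $y_{il}$ with $l<M-M_0$ vanish on $Z$. By \eqref{eq:codimB} we get $n(M-M_0)\le M\Sigma$. For large $M$ this contradicts $n>\Sigma$.

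\medskip\noindent\textit{Transfer.} Let $K$ be $p$-adic, and restrict the forms to any $K$-subspace $V$ of dimension $\Sigma+1\le cd^2+1$. The given component is a cone, so it meets $V$, and the restricted zero locus has a component of codimension $c'\le c$. If $c'=0$, the forms vanish on $V$. Otherwise discard forms until those remaining are linearly independent and have the same span. The sum of the squares of the $c'$ largest remaining degrees is at most $\Sigma$.

The number of variables, the number of forms and their degrees are now bounded in terms of $c$ and $d$. The codimension of the zero locus is a constructible function of the coefficients. So the existence of a nontrivial zero for all such systems is expressed by a single first-order sentence. We have proved this sentence for every $k((t))$ with $k$ PAC of characteristic zero. By \eqref{eq:AKE}, it holds in all $K$ whose residue characteristic exceeds some $p_1(c,d)$.

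Thus the common zeros in $K^n$ meet every $K$-subspace of dimension $\Sigma+1$ nontrivially. Their Zariski closure is a cone. If its codimension exceeded $\Sigma$, a general such subspace would meet it only at the origin. This proves the last assertion.
\end{proof}

We close by showing that the constants cannot be improved and that exceptional primes do occur.

\begin{example}\label{ex:sharp}
The reduced norm of a central division algebra of index $d$ over $K$ is a form of degree $d$ in $d^2$ variables with no nontrivial zero. Over $\overline K$ it becomes the determinant, which has threshold $1$.

Take such forms of degrees $d_1,\ldots,d_c$ in disjoint sets of variables. Their zero locus has codimension $c$ and no nontrivial $K$-point, while $n=d_1^2+\cdots+d_c^2$. So the bound on $n$ in Theorem \ref{thm:B} is sharp. If all the degrees equal $d$, the ideal they generate has $n=cd^2$, $\lct(\fa)=c$ and $\lct_K(\fa)=cd$, giving equality in Theorem \ref{thm:A}.

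Finally, for every fixed $K$ and every $i$ there is a form $F$ of some degree $d\ge2$ in $n>d^i$ variables with no nontrivial zero \cite{ArkhipovKaratsuba,Alemu}. It has $\lct(F)\le1$ and $\lct_K(F)=n/d>n^{1-1/i}$. Hence for no fixed $K$ does Theorem \ref{thm:A} hold for all $n$, even with the factor $\sqrt n$ replaced by any power of $n$ with exponent less than $1$.
\end{example}

\end{document}
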